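\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\En}{{\mathcal E}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\n}{\nabla}
\newcommand{\om}{\omega}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Convergence of the Conformal Calabi Flow in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed four-manifold with a conformal structure. The gradient flow of $\int R^2dv$ within the conformal class is the fourth order equation $\partial_tg=2(\Delta R)g$, known as the conformal Calabi flow. We prove that every solution converges smoothly, as $t\to\infty$, to a metric of constant scalar curvature. Nothing is assumed about the conformal class or the smooth initial metric. Convergence was previously known along a subsequence, in classes that contain an Einstein metric. The main step shows that the smallest bubble of a solution can shrink only by dissipating energy. As a consequence, the Bach flow converges from every Bach-flat initial metric.
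\end{abstract}

\maketitle

\section{Introduction}
We study a fourth order heat equation on the set of metrics in a fixed conformal class of a closed four-manifold. Its stationary points are the metrics of constant scalar curvature, and we prove that every solution converges to one of them.

The best known equation with these stationary points is Hamilton's Yamabe flow
$$\partial_tg=(\bar R-R)g\, ,$$
where $R$ is the scalar curvature and $\bar R$ is its mean. It exists for all time, and the difficulty lies in excluding the formation of spherical bubbles as $t\to\infty$. Brendle \cite{br} did this for arbitrary initial data in dimensions three to five, by means of the positive mass theorem.

On a surface there is a second natural equation, $\partial_tg=(\Delta R)g$. It is the flow of Calabi \cite{ca} in complex dimension one, and Chru\'sciel \cite{chr} proved that it always converges. It extends to higher dimensions in two ways. One may keep a K\"ahler class fixed. The resulting flow exists for all time on complex surfaces \cite{clwz}, but can become singular in high dimensions \cite{oa}. Or one may keep a conformal class fixed, as S.-C. Chang and J.-T. Wu did in dimension three \cite{cw} and Chang did in dimension four \cite{ch}. In dimension four the energy
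$$\En(g)=\int_MR^2\,dv$$
is scale invariant, and its gradient flow in a conformal class is, up to a constant factor,
\begin{equation}\label{flow}
\partial_tg=2(\Delta R)g\, .
\end{equation}
Chang found an analogue for (\ref{flow}) of the Bondi mass estimate used by Chru\'sciel. He obtained long time existence, and convergence along a sequence of times when the class contains an Einstein metric. To our knowledge, the behaviour at infinity in a general conformal class has remained open.

We settle this question. Theorem \ref{main} states that {\it on any closed four-manifold, and from any smooth initial metric, the solution of {\rm (\ref{flow})} exists for all time and converges smoothly to a metric of constant scalar curvature}. The new assertions are the bounds uniform in time and the convergence. Our argument treats finite and infinite time together, so it does not rely on the existence result of \cite{ch}. Equation (\ref{flow}) is also the restriction of the Bach flow of Bahuaud and Helliwell \cite{bh1} to a Bach-flat conformal class. We therefore get a large data convergence theorem for that flow, whose stability is studied in \cite{bgim}.

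There is no maximum principle for (\ref{flow}), and a metric of bounded energy may carry many bubbles, of very different volumes, joined by scalar-flat necks. We do not describe this configuration. We follow only the conformal radius $\rho$ of the smallest bubble, and prove, in a suitable sense, that
$$\frac{d}{dt}\log\rho\geq C\frac{d\En}{dt}\, .$$
The velocity of $\log\rho$ is essentially the component of $\Delta R$ along the potential of the conformal vector field that dilates the bubble. We compute this component by an integral identity in the spirit of Kazdan and Warner \cite{kw}. In that identity the necks, the other bubbles and the mass of $M$ all contribute with the same sign.

Several of the ideas have a history. Bubbles are followed through their parameters in the work of Bahri \cite{ba}, and Waldron \cite{wa} controls a concentration scale by dissipation for the Yang--Mills flow. Our reference metric is a variant of Schoen's test metric \cite{sc1}, in which mass is exchanged for scalar curvature as in Lohkamp's work \cite{lo}.

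The plan is the following. In \S\ref{static} we estimate conformal factors of bounded energy and attach two length scales to them. In \S\ref{evol} we derive the general properties of the flow and find its blow-up limits. In \S\ref{vel} we estimate the velocity of a bubble, and in \S\ref{glob} we prove the theorem. A few remarks close the paper.

\section{Conformal metrics of bounded energy}\label{static}
Let $M$ be a closed connected four-manifold with a conformal class. We call the class {\it positive} if its Yamabe constant is positive, and {\it round} if it is that of the standard $S^4$. We fix a unit volume metric $g_0$ in the class. If the class is round we take $g_0$ round, and if it is not positive we take $g_0$ with constant scalar curvature $R_0\leq0$; see \cite{lp}. Our Laplacian is $\Delta={\rm div}\,\n$, and $L=-6\Delta+R$ is the conformal Laplacian. We write $a_\pm=\max(\pm a,0)$.

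For $g=u^2g_0=e^{2w}g_0$ we have
\begin{equation}\label{conf}
L_0u=Ru^3,\qquad -\Delta_0w=|\n w|^2+\tfrac16(Ru^2-R_0),\qquad 6\Delta_g(u^{-1})=Ru^{-1}-R_0u^{-3},
\end{equation}
and $\En(g)=\int(Ru^2)^2dv_0$. Multiplying the second equation by $\phi^2$ and integrating gives
\begin{equation}\label{hardy}
\int|\phi\n w-\n\phi|^2dv_0=\int\Big(|\n\phi|^2+\tfrac16(R_0-Ru^2)\phi^2\Big)dv_0\, .
\end{equation}
These formulas hold with any metric of the class in place of $g_0$.

All balls $B_r=B_r(x)$ are $g_0$-balls, and $d$ is the $g_0$-distance to $x$. The $g_0$-mean of $\phi$ over $B$ is written $\phi_B$ or $\langle\phi\rangle_B$. We fix a small $r_0$, so that $g_0$ is very close to the Euclidean metric in normal coordinates on balls of radius $4r_0$. All metrics $g$ below satisfy $\En(g)\leq\Lambda$, and constants may depend on $\Lambda$ and $g_0$.

\subsection{Estimates for the conformal factor}
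\begin{lemma}\label{basic}
For concentric balls of radii $r\leq r'\leq r_0$ we have
\begin{enumerate}
\item[a)] $\int_{B_{2r}}|\n w|^2dv_0\leq Cr^2$, and hence $\langle|w-w_{B_r}|\rangle_{B_{2r}}\leq C$;
\item[b)] $|w_{B_{r'}}-w_{B_r}|\leq\frac52\log(r'/r)+C$;
\item[c)] $\langle u^{-4}\rangle_{B_r}\leq C\exp(-4w_{B_r})$.
\end{enumerate}
\end{lemma}

{\it Proof}. By (\ref{hardy}), $\|\phi\n w\|_2\leq2\|\n\phi\|_2+C\|\phi\|_4$. A cut-off function and the Poincar\'e inequality give a).

For b), let $\ell=\log(r'/r)$, and take $\phi=\min(1/r,1/d)$, cut off between $r'$ and $2r'$. In the Euclidean metric, $\|\n\phi\|_2^2=2\pi^2\ell+O(1)$ and $\|\phi\|_4^4=O(1+\ell)$. The Euclidean means of $w$ over the spheres of radii $r$ and $r'$ differ by at most
$$\frac1{2\pi^2}\int_{r<d<r'}\frac{|\n w|}{d^3}\leq\Big(\frac{\ell}{2\pi^2}\Big)^{1/2}\|\phi\n w\|_2\leq\tfrac94\ell+C(1+\ell)^{3/4}\leq\tfrac52\ell+C\, ,$$
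where $\frac94$ replaces $2$ to allow for the deviation of $g_0$ from the Euclidean metric. We apply this to the radii $\theta r,\theta r'$ and average over $0<\theta<1$ with weight $4\theta^3$. This gives b), because by a) the Euclidean and Riemannian means over a ball differ by a bounded amount.

For c), solve $-\Delta_0w_1=\frac16(Ru^2-R_0)$ on $B_{2r}$ with zero boundary values. After rescaling the ball to unit size, $w_1$ is bounded in $W^{2,2}\subset W^{1,4}$. Trudinger's inequality then bounds $\langle e^{4|w_1|}\rangle_{B_{2r}}$. The function $w-w_1-w_{B_r}$ is superharmonic, and its absolute value has bounded mean on $B_{2r}$. It is therefore bounded below on $B_r$. \qed

\medskip
Fix a small $\varepsilon_0>0$. The {\it oscillation scale} $\sigma(g)$ is the supremum of those $r\leq r_0$ such that $\langle|w-w_B|\rangle_B\leq\varepsilon_0$ for every ball $B$ of radius at most $r$. By the John--Nirenberg inequality, we may choose $\varepsilon_0$ so that
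\begin{equation}\label{jn}
\big\langle e^{48|w-w_B|}\big\rangle_B\leq C(K)\quad\hbox{for every ball of radius at most }\min(K\sigma(g),r_0)\, .
\end{equation}
Indeed, that inequality gives (\ref{jn}) for one small $K$. A covering argument and Lemma \ref{basic}\,a) then give it for every $K$.

\begin{lemma}\label{sob}
If $g$ has unit volume and $\sigma(g)\geq\sigma_0>0$, then $u$ and $u^{-1}$ are bounded in $L^{48}(g_0)$, and
$$\Big\|\phi-\int\phi\,dv\Big\|_{L^4(g)}\leq C\|\n\phi\|_{L^2(g)}\, ,$$
with constants that depend on $\sigma_0$.
\end{lemma}

{\it Proof}. By (\ref{jn}) and Lemma \ref{basic}\,a), $\int e^{48|w-w_M|}dv_0\leq C$, and the volume condition bounds $w_M$. Also, $\langle u^4\rangle_B^{1/4}\langle u^{-2}\rangle_B^{1/2}\leq C$ for all small balls. Muckenhoupt and Wheeden \cite{mw} proved that on $\RR^4$ this condition, for all cubes, implies $\|u\,(|\cdot|^{-3}*h)\|_4\leq C\|uh\|_2$. We apply their theorem on finitely many coordinate cubes, extending $u$ by reflections, to the inequality
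$$|\phi(x)-\phi_M|\leq C\int|\n\phi|\,d^{-3}dv_0\, .$$
The part of the integral away from $x$ is at most $C\|u^{-1}\|_2\|u\n\phi\|_2$. We obtain $\|u(\phi-\phi_M)\|_{L^4(g_0)}\leq C\|u\n\phi\|_{L^2(g_0)}$, which implies the assertion. \qed

\subsection{The radius of the smallest bubble}
On $\RR^4$ we set
$$U=\frac2{1+|y|^2}\, ,\qquad z_0=\frac{1-|y|^2}{1+|y|^2}\, ,\qquad \Psi=\frac{U^3}{12}\, ,\qquad k_0=-\Delta\Psi=z_0U^4\, .$$
Thus $U^2|dy|^2$ is the unit sphere, with scalar curvature $12$, and $z_0$ is its height function. A {\it bubble} of center $y_1$ and radius $r_1$ is a function $W=\log U((y-y_1)/r_1)+{\rm const}$. We define
$$\Theta_W(y,r)=r^{-4}\int W(y')\,k_0\Big(\frac{y'-y}{r}\Big)dy'\, ,\qquad \Theta_*=\int k_0\log U\,dy\, .$$
Since $U=1+z_0$, we have $\Theta_*>0$. If $W$ is constant, then $\Theta_W=0$.

\begin{lemma}\label{model}
Let $W$ be a bubble of center $y_1$ and radius $r_1$. For every $r$, the function $\Theta_W(\cdot,r)$ has its only maximum at $y_1$, and $\partial_r\Theta_W(y_1,r)>0$. Moreover, $\Theta_W(y_1,r_1)=\Theta_*$.
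\end{lemma}

{\it Proof}. We may assume that $W=\log U$. Then $\Theta_W(\cdot,r)$ is the convolution of $r^{-2}\Psi(\cdot/r)$ with $-\Delta W=4(2+|y|^2)/(1+|y|^2)^2$. Both are positive and strictly decreasing in $|y|$, which gives the first claim. The second follows from
$$\Theta_W(0,r)=4\int\Big(1-\frac1{(1+r^2|y|^2)^2}\Big)\frac{\Psi(y)}{|y|^2}\,dy\, ,$$
and the third is the definition of $\Theta_*$. \qed

\medskip
Fix a cut-off function $\chi$ that equals $1$ near $0$ and vanishes beyond $r_0/2$. For $x\in M$ and $0<r\leq r_0$, put
$$k_{x,r}=-\Delta_0\big(\chi(d)\,r^{-2}\Psi(d/r)\big)\, ,\qquad\Theta_g(x,r)=\int_Mw\,k_{x,r}\,dv_0\, .$$
Then $|k_{x,r}|\leq Cr^4(r^2+d^2)^{-4}$. The function $\Theta_g$ is smooth, it is unchanged when $g$ is multiplied by a constant, and $|\Theta_g|\leq Cr^2\|w\|_{C^2}$. We define $\rho(g)>0$ to be the least $r$ for which $\max_x\Theta_g(x,r)\geq\Theta_*$, or $r_0$ if there is no such $r$.

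\section{The evolution equation}\label{evol}
In terms of $w$, equation (\ref{flow}) reads
$$\partial_tw=f\, ,\qquad f:=\Delta_gR\, .$$
This is a quasilinear parabolic equation with principal part $-6e^{-4w}\Delta_0^2w$. It has a unique smooth solution on a maximal interval $[0,T)$ \cite{mm}. It preserves the volume, which we normalize to be $1$. We write $D=\|f\|_{L^2(g)}$ and take $\Lambda=\En(g(0))$.

\subsection{General properties of the flow}
We have $\partial_tdv=4f\,dv$ and $\partial_tR=-6\Delta f-2Rf$, and the variation of the Laplacian is $-2f\Delta+2\langle\n f,\n\cdot\rangle$. Integration by parts gives
\begin{equation}\label{mono}
\frac{d\En}{dt}=-12D^2\, ,\qquad\frac d{dt}\int R\,dv=-2\int|\n R|^2dv\, ,\qquad\|\partial_t(u^2)\|_{L^2(g_0)}=2D\, ,
\end{equation}
\begin{equation}\label{dD}
\frac{d}{dt}D^2=-\int\big(12(\Delta f)^2+4Rf\Delta f+2f^3\big)dv\, .
\end{equation}
In particular, $\int_0^TD^2dt<\infty$.

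\begin{proposition}\label{ui}
Suppose that $T<\infty$, or that the class is round, or that it is not positive. Then the functions $u(t)^4$ are uniformly integrable on $(M,g_0)$, and $w(t)$ is bounded in $L^1(g_0)$.
\end{proposition}

{\it Proof}. We start with an estimate of Bondi mass type \cite{ch}, obtained from Obata's computation \cite{ob}. The trace-free Ricci tensors satisfy $E_0=E+2u^{-1}(\n^2_gu)^\circ$ and ${\rm div}_gE=\frac14dR$. Hence
$$\frac d{dt}\int u^5dv_0=-5\int\langle\n u,\n R\rangle dv=10\int u\langle E,E_0-E\rangle dv\leq\frac52\int u|E_0|_{g_0}^2dv_0\, .$$
So $\int u^5dv_0\leq C(1+t)$, and this integral is non-increasing in the round class. This proves uniform integrability in the first two cases.

Now let $T=\infty$, and let $R_0\leq0$ be constant. Put $V=Ru^2=R_0-6u^{-1}\Delta_0u$ and $X=\int(V-R_0)^2u^{-1}dv_0$. By (\ref{conf}),
$$\frac d{dt}\int u^3dv_0=3\int R\,\Delta_g(u^{-1})\,dv=\frac12\int\frac{V(V-R_0)}{u}dv_0=\frac X2-6R_0\int\frac{|\n u|^2}{u^3}dv_0\geq\frac X2\, .$$
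Since $\int u^3dv_0\leq1$, the function $X$ is integrable in time, and $t_jX(t_j)\to0$ for some $t_j\to\infty$. At these times,
$$6\int|\n u|^2dv_0=\int(V-R_0)u^2dv_0\leq\Big(X\int u^5dv_0\Big)^{1/2}\to0\, .$$
Thus $u(t_j)\to1$ in $W^{1,2}$. The monotone quantity $\int R\,dv=\int(6|\n u|^2+R_0u^2)dv_0$ therefore tends to $R_0$. As $R_0\int u^2dv_0\geq R_0$, it follows that $\n u(t)\to0$ in $L^2$. So $u(t)\to1$ in $L^4$ as $t\to\infty$, and uniform integrability holds again.

In all three cases, $|w|\leq C$ on a set whose $g_0$-measure is bounded below. Lemma \ref{basic}\,a) now bounds $w$ in $L^1$. \qed

\subsection{Blow-up limits}
We write $\sigma(t)$ and $\rho(t)$ for the two scales of $g(t)$. Both have positive lower bounds on compact subintervals of $[0,T)$.

\begin{proposition}\label{blow}
Let $t_i\to T$, $x_i\in M$ and $r_i\to0$, and suppose that $\sigma(s)\geq cr_i$ for all $s\leq t_i$, with $c>0$ fixed. Set
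$$\lambda_i=r_i\exp\big(w(t_i)_{B_{r_i}(x_i)}\big)\, ,\qquad u_i(y,s)=\lambda_i^{-1}r_i\,u(\exp_{x_i}(r_iy),s)\, .$$
Along a subsequence, $\log u_i(\cdot,t_i)$ converges in $L^1_\loc(\RR^4)$ to a function $W$ that is a constant or a bubble. Furthermore, $\Theta_{g(t_i)}(\exp_{x_i}(r_iy),r_ir)\to\Theta_W(y,r)$, together with its derivative in $r$.

If in addition $\lambda_i^2D(t_i)\to0$, then $u_i(\cdot,t_i)\to e^W$ in $C^1_\loc$, and the scalar curvature of $\lambda_i^{-2}g(t_i)$ converges in $L^2_\loc$ to that of $e^{2W}|dy|^2$.
\end{proposition}

{\it Proof}. By Lemma \ref{basic}, $\log u_i(\cdot,t_i)$ is bounded in $W^{1,2}_\loc$, and its absolute value has mean $O(\log K)$ over $\{|y|\leq K\}$ for $2\leq K\leq r_0/r_i$. This gives a limit $W$. The rescaled kernels and their $r$-derivatives are $O((1+|y|)^{-8})$, so the claim about $\Theta$ follows.

By Jensen's inequality,
\begin{equation}\label{jensen}
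\lambda_i^4\leq C\vol_{g(t_i)}B_{r_i}(x_i)\, .
\end{equation}
So $\lambda_i$ is bounded, and by Proposition \ref{ui} it tends to $0$ if $T<\infty$. In either case $t_i-\lambda_i^4\to T$, and the integral $\delta_i$ of $D^2$ over $[t_i-\lambda_i^4,t_i]$ tends to $0$. Choose $s_i$ in this interval with $\lambda_i^2D(s_i)\to0$; under the additional hypothesis, choose $s_i=t_i$. By (\ref{mono}), the $L^2$ norm of $u_i(\cdot,s_i)^2-u_i(\cdot,t_i)^2$ is $O(\delta_i^{1/2})$.

From now on, $u_i$ stands for $u_i(\cdot,s_i)$. It converges to $e^W$ locally in measure. By Lemma \ref{basic}\,a) and (\ref{jn}), $u_i$ and $u_i^{-1}$ are bounded in $L^{48}_\loc$. Let $R_i$ be the scalar curvature of $g_i=\lambda_i^{-2}g(s_i)$. Then $\|\Delta R_i\|_{L^2(g_i)}=\lambda_i^2D(s_i)$, so
$$\int_M|\n R_i|^2dv_{g_i}=-\int_MR_i\Delta R_i\,dv_{g_i}\to0\, .$$
In the coordinates $y$, this says that $u_i\n R_i\to0$ in $L^2_\loc$, whence $\n R_i\to0$ in $L^{12/7}_\loc$. The energy bounds $R_i$ in $L^1_\loc$. Thus a subsequence of $R_i$ converges in $L^3_\loc$ to a constant $R_\infty$.

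The first equation in (\ref{conf}) now bounds $u_i$ in $W^{2,5/2}_\loc$. So $u_i$ converges locally uniformly to a solution $e^W$ of $-6\Delta e^W=R_\infty e^{3W}$, which is positive by the maximum principle. There is no such entire solution if $R_\infty<0$, by the Keller--Osserman estimate. If $R_\infty=0$, then $W$ is constant by Liouville's theorem. If $R_\infty>0$, then $W$ is a bubble by the theorem of Caffarelli, Gidas and Spruck \cite{cgs}.

Since $u_i$ is locally bounded above and below, $R_i$ is bounded in $W^{1,2}_\loc\subset L^4_\loc$, and $u_i$ in $W^{2,4}_\loc$. With respect to the rescaled background metric, $\Delta R_i=u_i^2\Delta_{g_i}R_i-2\langle\n\log u_i,\n R_i\rangle$. This is bounded in $L^p_\loc$ for $p<2$. Hence $R_i$ is bounded in $L^p_\loc$, and $u_i$ in $W^{2,p}_\loc$, for all finite $p$. The $C^1_\loc$ convergence follows. \qed

\section{The velocity of a bubble}\label{vel}
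Time plays no role in this section. We consider a sequence of metrics $g=u^2g_0$ of arbitrary volume with $\En(g)\leq\Lambda$, together with points $x$ and radii $\rho\to0$. The index $i$ of the sequence is suppressed, and all estimates are for large $i$. We use the coordinates $y=\rho^{-1}\exp_x^{-1}$, and write
$$\Sigma_K=\{|y|\leq K\}\, ,\qquad f=\Delta_gR\, ,\qquad\eta=\|f\|_{L^2(g)}\, ,\qquad I=\int_Mf\,k_{x,\rho}\,dv_0\, .$$
We make the following assumptions:
\begin{enumerate}
\item[(A1)] $\eta\to0$, $\rho u\to U$ in $C^1_\loc(\RR^4)$, and $R\to12$ in $L^2_\loc(\RR^4)$;
\item[(A2)] $\Theta_g(x,\rho)=\max\Theta_g(\cdot,\rho)=\Theta_*$;
\item[(A3)] either the class is positive and not round, or $u\to\infty$ in measure on $(M,g_0)$.
\end{enumerate}
Although $I$ is linear in $f$, we shall bound it from above by a multiple of $\eta^2$.

\subsection{A reference metric}
We use conformal normal coordinates \cite[\S5]{lp}. For each $x$ there is a metric $g_x=a_x^2g_0$, with $a_x=1+O(d^2)$, whose determinant in normal coordinates at $x$ is $1+O(d^5)$ and whose scalar curvature is $R_x=O(d^2)$. It may be chosen to depend smoothly on $x$, so that all constants below are uniform in $x$. Let $\tau$ be the $g_x$-distance to $x$, and $L_x$ the conformal Laplacian of $g_x$.

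\begin{lemma}\label{H}
There is a smooth function $H\geq c>0$ on $M\setminus\{x\}$ such that $H-\tau^{-2}=O(\tau)$, the gradient of $H-\tau^{-2}$ is bounded, and
$$L_xH=-bH\, ,\qquad0\leq b\leq Cd\, .$$
If the class is positive and not round, then $b\geq cd^2$.
\end{lemma}

{\it Proof}. Suppose first that the class is positive. Let $G$ be the Green's function of $L_x$, normalized to have leading term $\tau^{-2}$. As $L_x\tau^{-2}$ is bounded on a punctured neighbourhood of $x$, the function $G-\tau^{-2}$ is $C^1$ near $x$, and its value $A$ at $x$ depends continuously on $x$. The positive mass theorem states that $A>0$ unless the class is round, in which case $A=0$ \cite{sc2,lp}. Let $\psi>0$ solve $L_x\psi=1$, and put
$$h=\frac{A\psi}{\psi(x)G}\, ,\qquad H=Ge^{-h}\, .$$
Then $H=G-A\psi/\psi(x)+O(\tau^2)$ has the stated expansion. Using $L_x(G\phi)=-6G^{-1}{\rm div}(G^2\n\phi)$, we find $b=A/(\psi(x)G)+6|\n h|^2$, which has the stated bounds.

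If the class is not positive, $\psi=1/a_x$ satisfies $L_x\psi\leq0$ and $\psi(x)=1$. For a large $K$, take a smooth convex $\Gamma$ with $\Gamma(s)=0$ for $s\leq K-1$ and $\Gamma(s)=s-K$ for $s\geq K+1$. Put $H=\Gamma(\tau^{-2}+\tau)+K\psi$. The first term is supported near $x$. Since $\Gamma(s)\leq s\Gamma'(s)$, its image under $L_x$ is at most $(C-18/\tau)\Gamma'\leq0$. Near $x$ we have $H=\tau^{-2}+\tau+K(\psi-1)$, and the remaining claims follow. \qed

\medskip
Let $\mu=1/H=d^2(1+O(d^2))$, and define
$$N=\rho^2+\mu\, ,\qquad\hat g=\frac{4\rho^2}{N^2}\,g_x\, ,\qquad z=\frac{\rho^2-\mu}{N}\, ,\qquad\beta=\frac{b\mu N}{4\rho^2}\geq0\, .$$
On each $\Sigma_K$, the metric $\hat g$ converges in $C^1$ to that of the unit sphere, and $z\to z_0$. The rest of $M$ is squeezed towards the south pole: $\vol_{\hat g}(M\setminus\Sigma_K)\leq CK^{-4}$, and $z\leq-\frac12$ outside $\Sigma_2$. {\it For the rest of this section, integrals, gradients and norms refer to $\hat g$ unless marked otherwise.}

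\begin{lemma}\label{ref}
The metric $\hat g$ has the following properties.
\begin{enumerate}
\item[a)] $\hat R=12-\beta+O(N^{3/2})$, $\ \hat\Delta z=-4z+O(N^{3/2})$, and $|\n z|^2\leq C\rho^2/N$.
\item[b)] $\|N\|_2=o(\rho)$, $\|N^{3/2}\|_1=O(\rho^3)$, $\|\beta\|_1=O(\rho^2)$, $\|\beta\|_{4/3}=O(\rho)$, and $\beta=O(\rho^3)$ on each $\Sigma_K$. If the class is positive and not round, $\|\beta\|_1\geq c\rho^2$.
\item[c)] $\|\phi\|_4\leq C(\|\n\phi\|_2+\|\phi\|_2)$ for all $\phi$.
\end{enumerate}
\end{lemma}

{\it Proof}. With respect to $g_x$, Lemma \ref{H} gives
$$|\n\mu|^2=4\mu(1+\epsilon)\, ,\qquad\Delta\mu=8(1+\epsilon)-\tfrac16(R_x+b)\mu\, ,\qquad\epsilon=O(d^3)\, .$$
In particular $\mu\in W^{2,p}(M)$ for all finite $p$, which justifies the integrations by parts below. We compute
\begin{align*}
\hat R&=\frac{N^3}{4\rho^2}L_x(N^{-1})=12(1+\epsilon)+\tfrac14R_xN-\beta\, ,\\
\hat\Delta z&=\frac{N^4}6\Delta_{g_x}(N^{-3})=-4(1+\epsilon)z+\tfrac1{12}(R_x+b)\mu\, ,
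\end{align*}
and $|\n z|^2=4\rho^2\mu(1+\epsilon)/N^2$. This is a). Part b) follows by integration, since $dv_{\hat g}=16\rho^4N^{-4}dv_{g_x}$ and $\beta\leq C\rho^{-2}N^{5/2}$.

The ball $(B_{r_0},\hat g)$ is uniformly bi-Lipschitz to the unit sphere minus a small cap. There c) holds with a uniform constant, as one sees by extending $\phi$ into the cap by reflection. On $M\setminus B_{r_0/2}$, the metric $\hat g$ is uniformly equivalent to $\rho^2g_0$. On that set we have the scale invariant inequality $\|\phi\|_4\leq C(\|\n\phi\|_2+\|\phi\|_{L^4(B_{r_0}\setminus B_{r_0/2})})$. Together these give c). \qed

\medskip
We write $g=v^2\hat g$ and $\om=\log v$. Then
\begin{equation}\label{sys}
-\hat\Delta\om=|\n\om|^2+\tfrac16(Rv^2-\hat R)\, ,\qquad\hat\Delta R+2\langle\n\om,\n R\rangle=v^2f\, ,
\end{equation}
with $\|Rv^2\|_2^2\leq\Lambda$ and $\|v^2f\|_2=\eta$. By (A1), $\om\to0$ in $C^1$ on each $\Sigma_K$. The logarithmic growth bound of Lemma \ref{basic} then gives $\int\om\to0$. We multiply the metrics $g$ by constants tending to $1$ so that
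\begin{equation}\label{mean}
\int\om=0\, .
\end{equation}
This affects neither our assumptions nor the estimate we seek.

Let $k_j=-\partial k_0/\partial y_j$ for $1\leq j\leq4$. In normal coordinates, $\Delta_0$ is the Euclidean Laplacian up to terms $O(d^2)\partial^2+O(d)\partial$. Hence, on $B_{r_0}$, the measures $k_{x,\rho}dv_0$ and $\rho\,\partial_{x_j}k_{x,\rho}dv_0$ are $(k_0+O(N)U^4)dy$ and $(k_j+O(N)U^4)dy$. In particular,
\begin{equation}\label{kernel}
k_{x,\rho}\,dv_0=(z+O(N))\,dv_{\hat g}\quad\hbox{on }M\, .
\end{equation}
These five measures have total mass zero, and $w=\om+\log U+O(N)+{\rm const}$ on $B_{r_0}$. The integral $\int k_j\log U\,dy$ is $\Theta_*$ for $j=0$ and vanishes otherwise. So (A2) yields
\begin{equation}\label{orth}
\int_{|y|<r_0/\rho}\om\,k_j\,dy=O(\rho^2)+o(\rho)\|\om\|_2\, ,\qquad0\leq j\leq4\, .
\end{equation}

\subsection{Lower bounds away from the bubble}
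Outside $\Sigma_K$, both $v$ and $R$ may be very large. We show that they cannot be too small. We use Stampacchia's estimate \cite{st}: if $\|\phi\|_4\leq C\|\n\phi\|_2$ holds on $W^{1,2}_0(\Omega)$ for some metric, then for that metric
\begin{equation}\label{stamp}
\phi\in W^{1,2}_0(\Omega),\quad-\Delta\phi\leq F\quad\Longrightarrow\quad\sup\phi\leq C'\|F\|_{L^4(\Omega)}\vol(\Omega)^{1/4}\, ,
\end{equation}
where $C'$ depends only on $C$.

\begin{lemma}\label{lower}
We have $\inf_Mv\geq1-o(1)$. For every $\delta\in(0,1]$, and $i$ large depending on $\delta$,
\begin{equation}\label{key}
\int\Big(\frac{12}v-R\Big)_+\big(|\n\om|^2+\beta\big)\leq C\delta\big(\|\n\om\|_2^2+\rho^2\big)+C_\delta\eta^2\, .
\end{equation}
\end{lemma}

{\it Proof}. Suppose that $\Omega$ is a sequence of open sets with $\vol_g\Omega$ bounded and $\int_\Omega R_+^2dv_g\to0$. We claim that
\begin{equation}\label{sobg}
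\|\phi\|_{L^4(g)}\leq C\|\n\phi\|_{L^2(g)}\quad\hbox{for }\phi\in W^{1,2}_0(\Omega)\, .
\end{equation}
Indeed, the Sobolev inequality of $g_0$, applied to $u\phi$, gives
$$\|\phi\|_{L^4(g)}^2\leq C\int\big(6|\n\phi|_g^2+R\phi^2\big)dv_g+C_1(\vol_{g_0}\Omega)^{1/2}\|\phi\|_{L^4(g)}^2\, .$$
If the class is positive we may take $C_1=0$. Otherwise $\vol_{g_0}\Omega\to0$ by (A3). The term containing $R$ is absorbed by H\"older's inequality, and (\ref{sobg}) follows.

We apply this on $\{R<-\delta\}$, whose $g$-volume is at most $\Lambda/\delta^2$. For each $\delta>0$ we get
\begin{equation}\label{neg}
\|(R+\delta)_-\|_{L^4(g)}^2\leq C\int(R+\delta)_-f\,dv_g\leq C\eta\to0\, .
\end{equation}
In particular, $R_-$ is bounded in $L^4(g)$ on sets of bounded $g$-volume.

Next let $\Omega=\{\om<-\delta\}$. Its $\hat g$-volume tends to zero, so Lemma \ref{ref}\,c) allows us to use (\ref{stamp}) for $\hat g$. By (\ref{sys}), $\hat\Delta\om\leq C+R_-v^2$. As $v<1$ on $\Omega$, the right side is bounded in $L^4(\Omega,\hat g)$. Hence $\sup(-\om-\delta)_+\to0$, which proves the first assertion. From now on, $v\geq\frac12$.

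Finally let $\xi=12/v-R-\delta$ and $\Omega=\{\xi>0\}$. By (A1), $\vol_{\hat g}\Omega\to0$, so the part of $\Omega$ where $v<24/\delta$ has $g$-volume tending to zero. On the other part $R<-\delta/2$, and (\ref{neg}), with $\delta/4$ in place of $\delta$, gives the same conclusion. Thus $\vol_g\Omega\to0$. As $R\leq24$ on $\Omega$, (\ref{sobg}) holds there. By the third formula in (\ref{conf}),
$$-\Delta_g\xi=f-2Rv^{-1}+2\hat Rv^{-3}\leq f+F\, ,\qquad F=4R_-+C\, .$$
Let $\xi_1\in W^{1,2}_0(\Omega)$ solve $-\Delta_g\xi_1=F$. By (\ref{stamp}), $0\leq\xi_1\leq\delta$ for large $i$. The function $\phi=(\xi-\xi_1)_+$, extended by zero, satisfies
$$\Big(\frac{12}v-R\Big)_+\leq2\delta+\phi\, ,\qquad\int|\n\phi|_g^2dv_g\leq\int f\phi\,dv_g\, .$$
By (\ref{sobg}), $\|\n\phi\|_2+\|\phi\|_4\leq C\eta$, first for $g$ and then, because $v\geq\frac12$, for $\hat g$. Identity (\ref{hardy}) with background $\hat g$ now gives $\|\phi\n\om\|_2\leq C\eta$, since $\hat R\leq C$. Therefore
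$$\int\phi|\n\om|^2\leq C\eta\|\n\om\|_2\, ,\qquad\int\phi\beta\leq\|\phi\|_4\|\beta\|_{4/3}\leq C\eta\rho\, ,$$
and (\ref{key}) follows from Young's inequality. \qed

\medskip
We measure the distance from $g$ to the sphere by means of
$$Z=Rv-\frac{12}v\, ,\qquad P=\int\Big(Z^2+\max\Big(R,\frac{12}v\Big)\big(|\n\om|^2+\beta\big)\Big)\, ,\qquad Q=P+\|\om\|_2^2+\eta^2\, .$$

\begin{lemma}\label{coer}
$\displaystyle\rho^2+\|\om\|_4^2+\|R-12\|_2^2+\int(1+|R|)\big(|\n\om|^2+\beta\big)\leq CQ$.
\end{lemma}

{\it Proof}. Let $q=\|\n\om\|_2^2$ and $\gamma=1-1/v$, so that $-o(1)\leq\gamma\leq1$. Multiplying the first equation in (\ref{sys}) by $\gamma$ and integrating, we get
$$q=2\int\frac{|\n\om|^2}{v}+\frac16\int\gamma(12-Rv^2)+\frac16\int\gamma(\hat R-12)\, .$$
The first term is at most $P$. The last is at most $o(\rho^2)$, by Lemma \ref{ref} and the sign of $\beta$. For the middle term fix a large number $a$. On $\{v\leq a\}$ the integrand is $(1-v)Z\leq C_a(\om^2+Z^2)$. The integral over $\{v>a\}$ is at most
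$$\|12-Rv^2\|_2\,\big(\vol_{\hat g}\{v>a\}\big)^{1/2}\leq\frac{C\|\om\|_4^2}{(\log a)^2}\leq\frac{C(q+Q)}{(\log a)^2}\, .$$
Taking $a$ large, we obtain $q\leq CQ+o(\rho^2)$.

If the class is positive and not round, the inequality $1\leq1/v+|\om|$ gives
$$c\rho^2\leq\int\beta\leq P+C\rho\|\om\|_4\, .$$
In the other case of (A3), $\om\to\infty$ in $g_0$-measure on $M\setminus B_{r_0}$, where $dv_{\hat g}\geq c\rho^4dv_0$. Then $\rho=o(\|\om\|_4)$. Either way, $\rho^2\leq C(q+Q)$.

Combining the two estimates gives $q+\rho^2\leq CQ$. The other terms are bounded using Lemma \ref{ref}, inequality (\ref{key}) with $\delta=1$, and the formula $R-12=Z/v+12(v^{-2}-1)$. \qed

\subsection{An integral identity}
All terms linear in $\om$ and $R-12$ cancel from the following expression for $I$.

\begin{lemma}\label{ident}
Up to an error $O(\eta Q^{1/2})+o(Q)$,
\begin{equation}\label{id}
I=\int z\Big(\frac{Z^2}3+R\Big(2|\n\om|^2+\frac\beta3\Big)\Big)-48\int z\big(e^{-2\om}-1+2\om\big)-2\int(R-12)\langle\n\om,\n z\rangle\, .
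\end{equation}
In particular, $|I|\leq CQ$.
\end{lemma}

{\it Proof}. By (\ref{kernel}), $I$ differs from $\int v^2fz$ by at most $C\eta(\|v^{-2}-1\|_2+\|N\|_2)\leq C\eta Q^{1/2}$. The two equations (\ref{sys}) give
\begin{align*}
\int v^2fz&=\int R\big(\hat\Delta z-2\langle\n\om,\n z\rangle-2z\hat\Delta\om\big)\\
&=\int R\Big(\hat\Delta z-\frac{z\hat R}3+\frac{zRv^2}3+2z|\n\om|^2\Big)+24\int\om\hat\Delta z-2\int(R-12)\langle\n\om,\n z\rangle\, .
\end{align*}
We insert the values of $\hat R$ and $\hat\Delta z$ from Lemma \ref{ref}\,a). The error is at most
$$C\int(|R|+|\om|)N^{3/2}=O(\rho^3)+o(\rho)Q^{1/2}=o(Q)\, .$$
The terms that contain neither $\beta$ nor $\n\om$ add up to the integral of $z$ times
$$\frac{R^2v^2}3-8R-96\om=\frac{Z^2}3-48\big(e^{-2\om}-1+2\om\big)-48\, .$$
Since $\int\hat\Delta z=0$, we have $\int z=O(\rho^3)$, and (\ref{id}) follows. As $\om$ is bounded below, $0\leq e^{-2\om}-1+2\om\leq C\om^2$. So Lemma \ref{coer} gives $|I|\leq CQ$. \qed

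\subsection{The linearized system}
It remains to show that, when $\eta^2$ is negligible, the right side of (\ref{id}) comes entirely from the south pole, where $z$ is negative.

\begin{proposition}\label{speed}
For every sequence satisfying {\rm (A1)--(A3)} there is a constant $C$ such that $I\leq C\eta^2$.
\end{proposition}

{\it Proof}. If not, then along a subsequence $I>0$ and $\eta^2=o(I)$. By Lemma \ref{ident}, $\eta^2=o(Q)$.

Put $\tilde\om=Q^{-1/2}\om$ and $\tilde R=Q^{-1/2}(R-12)$. By Lemma \ref{coer}, they are bounded in $L^4$ and $L^2$ respectively. On each $\Sigma_K$ we have $\om\to0$ in $C^1$ and $\hat R-12=O(\rho^3)=o(Q^{1/2})$. Interior estimates for (\ref{sys}) therefore bound first $\tilde R$ in $W^{1,2}(\Sigma_K)$, and then $\tilde\om$ in $W^{2,2}(\Sigma_K)$. Along a subsequence, $\tilde R\to R_\infty$ in $L^2_\loc$ and $\tilde\om\to\om_\infty$ in $W^{1,2}_\loc$. The limits lie in $L^2(S^4)$, and away from the south pole they solve
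$$\Delta_{S^4}R_\infty=0\, ,\qquad-\Delta_{S^4}\om_\infty=4\om_\infty+\tfrac16R_\infty\, .$$
A point has zero $W^{2,2}$ capacity in dimension four, so these equations hold on all of $S^4$.

Since $\vol_{\hat g}(M\setminus\Sigma_K)\leq CK^{-4}$ and $|k_j|\leq CU^4$, we may pass to the limit in (\ref{mean}) and (\ref{orth}). Thus $\om_\infty$ has mean zero and $\int\om_\infty k_j\,dy=0$ for all $j$. The function $R_\infty$ is constant, and integrating the second equation shows that it is zero. Hence $\om_\infty$ is a first spherical harmonic,
$$\om_\infty=c_0z_0-\sum_{j=1}^4c_j\,\partial_j\log U\, .$$
Pairing with $k_0$ gives $c_0=0$. Pairing with $k_j$ gives $c_j\int(-\Delta\log U)k_0\,dy=0$. This integral is positive, because $-\Delta\log U$ is strictly decreasing in $|y|$, while $k_0$ has integral zero and the sign of $1-|y|$. So $\om_\infty=0$.

It follows that $\|\om\|_2^2=o(Q)$, and therefore $P=(1+o(1))Q$. It also follows that, for every $K$,
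$$\int_{\Sigma_K}\Big(Z^2+(R-12)^2+(1+|R|)\big(|\n\om|^2+\beta\big)\Big)=o(Q)\, .$$
The second integral in (\ref{id}) is then $o(Q)$. So is the third, since $|\n z|\leq C/K$ outside $\Sigma_K$. In the first we may discard $\Sigma_2$. On its complement we use $z\leq-\frac12$ and
$$R=\max(R,12/v)-(12/v-R)_+\, .$$
By (\ref{key}) and Lemma \ref{coer}, we conclude that
$$I\leq-\tfrac16P+C\delta Q+C_\delta\eta^2+o(Q)\leq\big(-\tfrac16+C\delta+o(1)\big)Q\, .$$
For small $\delta$ this is negative, a contradiction. \qed

\section{Global existence and convergence}\label{glob}
We return to the maximal unit volume solution $g(t)$, $0\leq t<T\leq\infty$.

\subsection{A lower bound for the scales}
\begin{proposition}\label{noconc}
We have $\inf_{t<T}\sigma(t)>0$.
\end{proposition}

{\it Proof}. Suppose not. The function $\rho$ is lower semicontinuous, so we may define
$$\underline\sigma(t)=\inf_{s\leq t}\sigma(s)\, ,\qquad m(t)=\min_{s\leq t}\rho(s)\, .$$

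We first show that $m\leq C\underline\sigma$ near $T$. Otherwise $m(t_i')/\underline\sigma(t_i')\to\infty$ for some $t_i'\to T$. Choose $t_i\leq t_i'$ with $\sigma(t_i)\leq2\underline\sigma(t_i')$. Then $\sigma(t_i)\to0$, so $t_i\to T$. There are balls $B_{r_i}(x_i)$, with $r_i\leq2\sigma(t_i)$, on which the mean oscillation of $w(t_i)$ exceeds $\varepsilon_0$. Proposition \ref{blow} applies to them. The limit is not constant, so it is a bubble. By Lemma \ref{model}, $\Theta_W>\Theta_*$ somewhere. Hence $m(t_i')\leq\rho(t_i)\leq Cr_i\leq4C\underline\sigma(t_i')$, a contradiction. In particular, $m(t)\to0$.

Call $t$ a {\it record time} if $\rho(t)=m(t)$. We claim that there is a constant $C_2$ with the following property. If $t$ is a record time close to $T$, and $\Theta_{g(t)}(x,\rho(t))=\Theta_*$, then at $(x,\rho(t))$
\begin{equation}\label{claim}
r\,\partial_r\Theta_{g(t)}\geq1/C_2\, ,\qquad\partial_t\Theta_{g(t)}\leq C_2D(t)^2\, .
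\end{equation}
It is enough to prove this along a subsequence of any sequence of such pairs $(t_i,x_i)$ with $t_i\to T$. Let $\rho_i=\rho(t_i)$. Since $\underline\sigma(t_i)\geq\rho_i/C$, Proposition \ref{blow} applies with $r_i=\rho_i$. The limit satisfies $\Theta_W(0,1)=\max\Theta_W(\cdot,1)=\Theta_*$. By Lemma \ref{model}, it is a bubble of center $0$ and radius $1$, and the first inequality in (\ref{claim}) follows. After multiplying the $\lambda_i$ by a fixed constant, we have $W=\log U$.

Now $\partial_t\Theta=\int fk_{x_i,\rho_i}dv_0$. Put $\eta_i=\lambda_i^2D(t_i)$. Passing to a subsequence, either $\eta_i\geq\eta_0>0$ or $\eta_i\to0$. In the first case, we sum over dyadic annuli and use Lemma \ref{basic}\,b) and c):
$$\int k_{x_i,\rho_i}^2u^{-4}dv_0\leq C\lambda_i^{-4}\sum_{j\geq0}2^{-16j}\,2^{4j}\,2^{10j}\leq C\lambda_i^{-4}\, .$$
Therefore $\partial_t\Theta\leq C\lambda_i^{-2}D\leq C\eta_0^{-1}D^2$.

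In the second case, the metrics $\lambda_i^{-2}g(t_i)$ satisfy (A1) and (A2). They also satisfy (A3). Indeed, if the class is round or not positive, Proposition \ref{ui} and (\ref{jensen}) show that $\lambda_i\to0$ while $w(t_i)$ stays bounded in $L^1$. Proposition \ref{speed} gives $\lambda_i^4\partial_t\Theta\leq C\eta_i^2=C\lambda_i^4D^2$. This proves (\ref{claim}).

Let $t$ be a record time close to $T$. By (\ref{claim}) and the implicit function theorem, there is a smooth function $r(s)$, defined near $t$, with
$$r(t)=m(t)\, ,\qquad\Theta_{g(s)}(x,r(s))=\Theta_*\, ,\qquad(\log r)'(t)\geq-C_2^2D(t)^2\, .$$
For $s<t$ we have $m(t)\leq m(s)\leq r(s)$. So $m$ is continuous from the left at $t$, and the lower left Dini derivative of $\log m$ there is at least $-C_2^2D(t)^2$. If $t$ is not a record time, $m$ is constant just to the left of $t$, and the same holds. Also, $m$ is continuous from the right, because $\rho$ is lower semicontinuous. Consequently
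$$\log m(t)+C_2^2\int_0^tD^2ds$$
is non-decreasing near $T$. As the integral is bounded, this contradicts $m(t)\to0$. \qed

\subsection{Higher order estimates}
\begin{proposition}\label{smooth}
We have $T=\infty$, and $w(t)$ is bounded in $C^k(M)$ for every $k$, uniformly in $t$.
\end{proposition}

{\it Proof}. By Proposition \ref{noconc}, Lemma \ref{sob} holds uniformly along the flow. With norms taken in $g(t)$, it gives $\|f\|_4^2\leq CD\|\Delta f\|_2$ and $\|R\|_4^2\leq C(1+D)$. From (\ref{dD}) we get
$$\frac d{dt}D^2\leq-12\|\Delta f\|_2^2+C(1+D)^{1/2}D^{1/2}\|\Delta f\|_2^{3/2}+CD^2\|\Delta f\|_2\leq C(1+D^2)D^2\, .$$
Since $D^2$ is integrable, $\log(1+D^2)$ is bounded.

Thus $Ru$ is bounded in $L^4(g_0)$, and both $Ru^2$ and $Ru^3$ are bounded in $L^3(g_0)$. The equation $L_0u=Ru^3$ bounds $u$ in $W^{2,3}\subset C^0$, and the Harnack inequality bounds it from below. Since $\int|\n R|^2dv\leq CD$, the argument that ends the proof of Proposition \ref{blow} bounds $w$ in $W^{2,p}$ for all finite $p$. As $\partial_tw$ is bounded in $L^2$, interpolation shows that $w$ is uniformly H\"older continuous in space and time.

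The flow has the form
$$\partial_tw+6e^{-4w}\Delta_0^2w=e^{-4w}\big(\n w*\n^3w+{\mathcal P}(\n w,\n^2w)\big)\, ,$$
where ${\mathcal P}$ is a polynomial with smooth coefficients. Its leading coefficient is uniformly continuous, its third order coefficients are bounded, and ${\mathcal P}$ is bounded in every $L^p$. The linear parabolic $L^p$ estimates bound $\n^3w$ in a parabolic H\"older norm, and the Schauder estimates then bound all derivatives. A solution with these bounds extends past any finite time. \qed

\subsection{Convergence}
We can now prove the result announced in the introduction.

\begin{theorem}\label{main}
Let $g$ be any smooth metric on a closed four-manifold. The solution of $\partial_tg=2(\Delta R)g$ that starts at $g$ exists for all $t\geq0$. As $t\to\infty$, it converges in $C^\infty$ to a metric of constant scalar curvature conformal to $g$.
\end{theorem}

{\it Proof}. By Proposition \ref{smooth} and (\ref{mono}), there are times $t_j\to\infty$ such that $D(t_j)\to0$ and $w(t_j)$ converges smoothly to some $w_\infty$. The limit metric has harmonic, hence constant, scalar curvature. The energy decreases to $\En_\infty=\En(w_\infty)$.

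We finish with Simon's argument \cite{si}. The functional $\En(w)=\int(R_0-6\Delta_0w-6|\n w|^2)^2dv_0$ has gradient $-12e^{4w}f$. This is a polynomial map from $W^{4,2}$ to $L^2$. Its derivative at $w_\infty$ is $72\Delta_0^2$ plus lower order terms, and so is Fredholm of index zero. For an analytic gradient map with this property, the \L ojasiewicz--Simon inequality holds \cite{fm}: there is $\theta\in(0,\frac12]$ such that
$$|\En(w)-\En_\infty|^{1-\theta}\leq C\|e^{4w}f\|_{L^2(g_0)}$$
on a $W^{4,2}$-neighbourhood of $w_\infty$.

If $\En=\En_\infty$ at some time, the solution is stationary from then on. Otherwise, as long as $w(t)$ lies in this neighbourhood,
$$-\frac d{dt}(\En-\En_\infty)^\theta\geq c\|\partial_tw\|_{L^2(g_0)}\, .$$
So the $L^2$-length of the path from time $t_j$ until it leaves the neighbourhood tends to zero as $j\to\infty$. By Proposition \ref{smooth} and interpolation, closeness in $L^2$ implies closeness in every $C^k$. For large $j$ the path therefore never leaves, and it converges smoothly to $w_\infty$. \qed

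\medskip
The Bach flow of \cite{bh1} is the equation $\partial_tg=B+\frac1{12}(\Delta R)g$, where $B$ is the Bach tensor.

\begin{corollary}
On a closed four-manifold, the Bach flow that starts at any Bach-flat metric exists for all time. It converges smoothly to a Bach-flat metric of constant scalar curvature in the same conformal class. This applies in particular to all self-dual, anti-self-dual and conformally Einstein initial metrics.
\end{corollary}

{\it Proof}. The condition $B=0$ is conformally invariant. So if $g(t)$ solves (\ref{flow}) with this initial metric, then $g(t/24)$ solves the Bach flow. Solutions of the Bach flow are unique \cite{bh2}. \qed

\section{Further remarks}
Every metric of constant scalar curvature is stationary, so the limit in Theorem \ref{main} need not minimize the Yamabe functional. In a class that is not positive there is only one such metric of given volume, and it attracts all solutions of that volume. On the round sphere the limit is a round metric \cite{ob}, and no conformal diffeomorphisms are needed to obtain convergence.

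The positive mass theorem enters only through the construction of $H$ in Lemma \ref{H}. Where the mass is zero or undefined, Proposition \ref{ui} takes its place. It keeps a definite volume outside every bubble, and the neck that leads to this volume dominates the errors.

Proposition \ref{noconc} is proved by contradiction, so we obtain no explicit bounds in terms of the initial metric. We have also used the fixed conformal class throughout, and our argument says nothing about the Bach flow when the Bach tensor does not vanish.

\end{document}
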